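# On the growth of the Erdős–Szekeres sine product $\prod_{j=1}^n|2\sin\pi a_jx|$ for arbitrary exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1959 Erdős and Szekeres asked how small the maximum of $\prod_{j=1}^n|2\sin\pi a_jx|$ can be made by a choice of positive integers $a_j$. The choice $a_j=j$ gives Sudler's product. We prove that the maximum is always at least $\exp((\log n)^{13/6-o(1)})$. Belov and Konyagin showed that $\exp(O(\log^4n))$ is attainable. Our main tool is an inverse theorem for Littlewood's $L^1$ problem which remains valid when the norm exceeds its minimum by a power of $\log n$. The same method shows that a non-negative cosine polynomial with non-negative integer coefficients of sum $n$ has constant term at least $(\log n)^{7/6-o(1)}$.

*MSC 2020:* 11C08, 11B30, 30C10, 42A05

## 1. Introduction

For positive integers $a_1,\dots,a_n$, not necessarily distinct, put
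$$S(x)=\prod_{j=1}^n|2\sin\pi a_jx|=\prod_{j=1}^n|1-e^{2\pi ia_jx}|,\qquad f(n)=\inf_{a_1,\dots,a_n}\max_xS(x).$$

When $a_j=j$ this is Sudler's product, which occurs in partition theory, $q$-series and quasi-periodic dynamics. Verschueren and Mestel [25] showed that at the golden rotation number it lies between two powers of $n$. They contrasted this with its maximum over $x$, which grows exponentially.

Can other exponents make the product small at every rotation number at once? This question, the growth of $f(n)$, is the central problem of the paper of Erdős and Szekeres [12] with which the subject began. It also bears on the Prouhet–Tarry–Escott problem, since $\prod(1-z^{a_j})$ is an integer polynomial with a zero of order $n$ at $1$.

## 2. A brief survey of earlier results

### 2.1 Initial remarks

Write $e(x)=e^{2\pi ix}$. Let $m(z)$ be the number of $j$ with $a_j=|z|$, and put
$$T(x)=\sum_{z\in\mathbb Z}m(z)e(zx),\qquad F(x)=-2\log S(x)=\sum_{k\ge1}\frac{T(kx)}k,\qquad L=\log\max S .$$
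Since $F$ has mean zero,
$$F\ge-2L,\qquad \|F\|_1\le4L.\tag{2.1}$$
The problem is therefore a one-sided estimate for a sum of dilates of a cosine polynomial with integer coefficients.

### 2.2 Growth of Sudler's product

Sudler [22] found the exponential growth rate of the maximum. Building on [25], Grepstad, Kaltenböck and Neumüller [13] proved that at the golden rotation the product is bounded away from zero. Aistleitner, Technau and Zafeiropoulos [1] showed that at $[0;b,b,\dots]$ this holds exactly when $b\le5$. These results concern one rotation number and one choice of exponents.

### 2.3 Growth of $f(n)$

Erdős and Szekeres obtained $f(n)\ge\sqrt{2n}$ and $f(n)^{1/n}\to1$. Erdős expected $f(n)$ to exceed every power of $n$. The best published lower bound known to us is Tang's $f(n)\ge2\sqrt n$ [23]. For restricted exponents see Bourgain and Chang [10].

The upper bound was lowered by Atkinson [4], Odlyzko [19] and Kolountzakis [15], and then by Belov and Konyagin [7] to $\log f(n)\ll\log^4n$. The last three results go through the least constant term $K(n)$ of a non-negative cosine polynomial whose other coefficients are non-negative integers of sum $n$. Belov and Konyagin proved $K(n)\ll\log^3n$. Their lower bounds require monotone coefficients. Repetitions are essential here, since for distinct frequencies the constant term is at least a power of $n$ [6].

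### 2.4 Littlewood's problem and its inverse

The solution of Littlewood's conjecture by Konyagin [16] and by McGehee, Pigno and Smith [18] gives $\|T\|_1\gg\log n$, and hence $K(n)\gg\log n$. After work of Bloom and Green [8], Alsalem [2, 3] proved an inverse theorem: for fixed $C$, an integer sequence with $\|T\|_1\le C\log n$ is close to a signed sum of $O_C(1)$ arithmetic progressions. We need to let $C$ be a power of $\log n$.

## 3. Statement of the main result and overview of the proof

**Theorem 3.1.** *As $n\to\infty$, we have $\log f(n)\ge(\log n)^{13/6-o(1)}$.*

In particular $f(n)$ exceeds every power of $n$, and
$$\tfrac{13}6-o(1)\le\frac{\log\log f(n)}{\log\log n}\le4+o(1).$$

### 3.1 Overview of the proof (sections 4–8)

One factor $\log n$ comes from Littlewood's inequality, and a second from the sum over $k$ in $F$. To pass the exponent $2$ we must show that positivity makes $\|T\|_1$ larger than Littlewood's bound by a power of $\log n$.

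We call a height $s$ *tame* if, roughly, the part of $T$ of size about $s$ has integral at most $(\log n)^{1/6}$.

In section 5 we show that at a tame height a product of $r$ random differences nearly annihilates $m$. The combination of damping by an outer function, covering by progressions and taking random differences is due to Alsalem [3]. The damping goes back to [18]. Our rounding argument differs in that it never sees the $2^r$ translates of an error together. This permits polynomial bounds.

In section 6 we deduce that $T$ is large only near rationals with a few denominators.

In section 7 we conclude that $m$ is nearly a step function on residue classes. Positivity forces steps at many scales, and together they give $T$ an integral of at least $(\log n)^{7/6-o(1)}$ near those rationals.

So $T$ has a large integral whether or not tame heights exist. In section 8 we show that the dilates $T(kx)/k$ of this part of $T$ do not cancel in $F$. This gains the last factor $(\log n)^{1-o(1)}$.

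## 4. Preliminaries

### 4.1 Notation

We write $\mathbb T=\mathbb R/\mathbb Z$, and $\|x\|$ for the distance from $x$ to $\mathbb Z$. The measure or cardinality of a set is $|\cdot|$. The $k$-fold sumset of $G$ is $kG$, and $v\cdot G$ is its dilate by $v$.

For a sequence $\varphi$ on $\mathbb Z$ put
$$\hat\varphi(x)=\sum_z\varphi(z)e(zx),\qquad\|\varphi\|_W=\|\hat\varphi\|_1,\qquad\Delta_h\varphi(z)=\varphi(z)-\varphi(z+h).$$
The norm $\|\cdot\|_W$ is submultiplicative. The uniform probability measure on a finite set $G$ is $\mu_G$, and $\operatorname{Spec}_\eta(G)=\{x:|\hat\mu_G(x)|\ge\eta\}$.

Fix a Schwartz function $\varpi\ge0$ on $\mathbb R$ which is at least $1$ on $[-1,1]$ and whose Fourier transform is supported in $[-\frac12,\frac12]$.

### 4.2 Parameters used in this paper

Throughout, $n$ is large and $\ell=\log n$. Let $C_0$ be a large absolute constant, let $\lambda=\exp((\log\ell)^{2/3})=\ell^{o(1)}$, and put
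$$A=\ell^5,\quad M=\ell^{1/6},\quad Y=\exp((\log\ell)^{C_0}),\quad y=e^{\lambda},$$
$$Q=\exp(\ell^{1/2}),\quad B=\exp(10^5\ell^{2/3}),\quad R=e^{\ell/\lambda^2},\quad N=e^{\ell/\lambda}.$$
In the list $A,Y,y,e^M,Q,B,R,N,n$, each term is the next one raised to the power $o(1)$. The *levels* are
$$s_t=nY^{-2t},\qquad1\le t\le t_0=\lfloor\log N/(20\log Y)\rfloor=\ell^{1-o(1)} .$$
Thus $s_t\ge nN^{-1/10}$.

By Appendix A we may assume that $L\le2\ell^3$ and $a_j\le\exp(\ell^9)$. An integer is *moderate* if its modulus is at most $\exp(\ell^{10})$. If $\varphi$ is supported on moderate integers, restricting it to an interval multiplies $\|\varphi\|_W$ by $O(\ell^{10})$.

Möbius inversion and the divisor bound give
$$\Big\|T-\sum_{k\le n^3}\frac{\mu(k)}kF(k\,\cdot)\Big\|_2\le2n\Big(\sum_{j>n^3}\frac{d(j)^2}{j^2}\Big)^{1/2}\le1 .\tag{4.1}$$
With (2.1), this yields $\|m\|_\infty\le\|T\|_1\le A/2$.

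### 4.3 Results from additive combinatorics

We use the large sieve, the Plünnecke–Ruzsa inequalities and Ruzsa's triangle inequality in their usual forms. We also use the following results, in which $K\ge2$ and $Z\subset\mathbb Z$ is finite.

* **Balog–Szemerédi–Gowers** (see [24]). If $\|\hat1_Z\|_4^4\ge|Z|^3/K$, then some $Z_1\subset Z$ has $|Z_1|\ge K^{-O(1)}|Z|$ and $|2Z_1|\le K^{O(1)}|Z_1|$.
* **Sanders** [21]. If $|2Z|\le K|Z|$, then $2Z-2Z$ contains a proper progression $P=\{\sum_{i\le d}n_iv_i:|n_i|\le N_i\}$ of rank $d\le(\log 2K)^{O(1)}$, with $|P|\ge|Z|\exp(-(\log 2K)^{O(1)})$.
* **Freiman** (see [24]). If $|2Z|\le3|Z|-4$, then $Z$ lies in an arithmetic progression with at most $|2Z|-|Z|+1$ terms.
* **Raikov** [20]. Non-empty closed subsets of $\mathbb T$ satisfy $|U+V|\ge\min(1,|U|+|V|)$.

Let $\rho\ge0$ be continuous and subadditive on $\mathbb T$, with $|\{\rho\le b_0\}|<1$. As in Halász [14], Raikov's inequality gives
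$$|\{\rho\le b\}|\le2(b/b_0)\,|\{\rho\le b_0\}|\qquad(0<b\le b_0).\tag{4.2}$$
For any probability measure $\mu$ on $\mathbb Z$, the function $(1-|\hat\mu|^2)^{1/2}$ is subadditive.

### 4.4 Progressions and spectra

**Lemma 4.1.** *Let $s\ge n^{1/2}$ and $A\le K\le\exp((\log\ell)^{O(1)})$. Suppose that $\|\varphi\|_W\le A$, that $|\hat\varphi|\le s$, and that $|\varphi|>1/100$ on a set $Z$ with $|Z|\ge s/K$. Then there are a proper progression $P\subset2Z-2Z$ and a set $Z'\subset Z$, lying in a translate of $P$, such that*
$$\operatorname{rank}P\le\log K',\qquad s/K'\le|Z'|\le|P|\le K's,\qquad\Big|\sum_z\varphi(z)\mu_{Z'}(z)\Big|\ge\frac1{200},$$
*where $\log K'=(\log K)^{O(1)}$.*

*Proof.* Parseval's identity gives $|Z|\le10^4As$. Pass to a quarter of $Z$ on which $\operatorname{Re}(\zeta\varphi)\ge1/200$ for one fourth root of unity $\zeta$. Hölder's inequality gives $|Z|/200\le A^{3/4}s^{1/4}\|\hat1_Z\|_4$. The first two results of section 4.3 now provide $Z_1$ and $P\subset2Z_1-2Z_1$. Since $|Z_1+P|\le K^{O(1)}|Z_1|$, some translate of $P$ contains $K^{-O(1)}|P|$ points of $Z_1$. ∎

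We choose $C_0\ge3$ so that $K'\le Y^{1/10}$ when $K=A^4$. The *direction* of such a progression $P$ is the generator $v>0$ of its longest side. That side has length $N_v\ge\exp(\ell/(\log\ell)^{O(1)})\ge N^{10}$.

**Lemma 4.2.** *Let $P$ be as above, of rank $d$ and direction $v$. Let $G$ lie in a translate of $P$, with $|G|\ge\alpha|P|$.*

1. *The set $v\cdot\operatorname{Spec}_\eta(G)$ is covered by $2\alpha^{-1}\eta^{-2}$ arcs of length $2N^{-10}$.*
2. *Put $k=\eta^{-2}(d+\log\alpha^{-1})$. There is $G'\subset P$ with $\log(|P|/|G'|)\ll k\log(kY)$ such that $\|hx\|\le1/Y$ for all $h\in G'-G'$ and $x\in\operatorname{Spec}_\eta(G)$.*

*Proof.* (1) Take a maximal family of points $x_j\in\operatorname{Spec}_\eta(G)$ such that the $vx_j$ are $1/N_v$-separated. Split the translate of $P$ into progressions of difference $v$. Cauchy–Schwarz over these progressions, and the large sieve on each, give $\sum_j|\hat\mu_G(x_j)|^2\le2/\alpha$.

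(2) This is a local form of Chang's lemma [11]. Translate $G$ into $P$, and put $P^*=\{x:\|v_ix\|\le1/N_i\text{ for all }i\}$. Let $\Xi$ be a finite subset of $\operatorname{Spec}_\eta(G)$ with no non-trivial $\{0,\pm1\}$-combination in $P^*$.

Push the weight $\prod_i\varpi(n_i/N_i)$ forward to $\mathbb Z$. It majorises $1_P$, has mass $e^{O(d)}|P|$, and has transform vanishing outside $P^*$. Choose unimodular $c_\xi$ with $c_\xi\hat\mu_G(\xi)\ge\eta$. By Jensen's inequality and
$$e^{\eta t}\le\cosh\eta+t\sinh\eta\qquad(|t|\le1),\tag{4.3}$$
we have
$$e^{\eta^2|\Xi|}\le\sum_z\mu_G(z)\exp\Big(\eta\operatorname{Re}\sum_{\xi\in\Xi}c_\xi e(\xi z)\Big)\le\alpha^{-1}e^{O(d)}e^{\eta^2|\Xi|/2}.$$
Hence $|\Xi|\ll k$.

If $\Xi$ is maximal, every point of $\operatorname{Spec}_\eta(G)$ is a $\{0,\pm1\}$-combination of $\Xi$ plus a point of $P^*$. Partition $P$ by specifying each $\xi z$ to within $1/(2Y|\Xi|)$ and each $n_i/N_i$ to within $1/(2Yd)$. Let $G'$ be the largest part. ∎

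## 5. The decomposition $\Pi m=\Pi g_0+\sum\Pi_ig_i+\varepsilon$

### 5.1 Damping and rounding

Let $s\ge n^{1/2}$ and $X\in\mathbb Z\cup\{-\infty\}$. Let $T_*$ be a Lipschitz function with $\|T_*\|_1\le A$ whose Fourier coefficients agree with $m$ on $z\ge X$.

Let $u$ be the complex conjugate of the outer function of modulus $\min(1,s/|T_*|)$. Its coefficients vanish for $z>0$, and its mean is $\exp\int\log|u|\ge1-A/s$. Define sequences $\kappa$ and $\psi$ by $\hat\kappa=1-u$ and $\hat\psi=uT_*$. Since $|u|\le1$, so that $\operatorname{Re}(1-u)\ge0$, we have
$$\|\kappa\|_\infty\le\frac{2A}s,\qquad\|\kappa\|_2^2\le\frac{2A}s,\qquad|\hat\psi|=\min(|T_*|,s),\qquad\|\psi\|_2^2\le As.\tag{5.1}$$

Given a partition $\Gamma_0,\dots,\Gamma_r$ of $\mathbb T$ with $r\le400M$, put
$$\hat\psi_i=\hat\psi\,1_{\Gamma_i},\qquad Z=\{z:|\psi_0(z)|>1/100\}.$$
The partition is *admissible* if $|Z|\le s/A^4$.

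For integers $h_1,\dots,h_r$, let $\Pi=\Delta_{h_1}\cdots\Delta_{h_r}$, and let $\Pi_i$ be this product without its $i$th factor. For $I\subset\{1,\dots,r\}$ put $h_I=\sum_{i\in I}h_i$.

**Proposition 5.1.** *Take an admissible partition. Let $h_1,\dots,h_r$ be independent random integers, non-negative unless $X=-\infty$. Suppose that*

* *(a) with probability at least $1-1/Q$, we have $\int_{\Gamma_i}|\hat\psi(x)||1-e(h_ix)|\,dx\le1/A$ for all $i\ge1$;*
* *(b) $\mathbb P(h_i\pm h_j=z)\le1/(s\sqrt Q)$ for all $i\ne j$ and all $z$.*

*Then with probability at least $1-Q^{-1/10}$,*
$$\Pi m=\Pi g_0+\sum_{i=1}^r\Pi_ig_i+\varepsilon\quad\text{on }z\ge X,\qquad\|\varepsilon\|_1\le sQ^{-1/10}.\tag{5.2}$$
*The $g_i$ are supported on $Z$ and bounded by $2A$. The sequence $g_0$ is not random, and $g_i$ depends only on $h_i$.*

*Proof.* Let $U$ be the set of $z$ such that $|\kappa(z)|>2^{-r}/s$ or $|\psi_i(z)|>4^{-r}/A$ for some $i\ge0$. Then $Z\subset U$, and $|U|\le sQ^{o(1)}$ by (5.1).

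Call $a\in\mathbb Z$ *exceptional* if $a+h_I$ and $a+h_J$ both lie in $U$ for some $I,J$ with $|I\triangle J|\ge2$. By (b), the expected number of exceptional points is at most $4^r|U|^2/(s\sqrt Q)$. So with the required probability (a) holds and there are at most $sQ^{-1/4}$ exceptional points. Fix such $h_i$.

If $a$ is not exceptional, then $a+h_I\in U$ for at most two sets $I$, and two such sets differ in one index. By (a), $|\Delta_{h_i}\psi_i|\le1/A$. Hence, with $\psi^\flat=1_Z\operatorname{Re}\psi_0$,
$$|\operatorname{Re}\Pi\psi(a)-\Pi\psi^\flat(a)|\le\frac2{100}+\frac{2r+1}A\le\frac1{10}.\tag{5.3}$$

Put $w=\Pi m$. Since $\kappa$ is supported on $z\le0$, we have $w-\kappa*w=\Pi\psi$ on $z\ge X$. We claim that
$$|\kappa*w(a)|\le1/4\qquad(a\ge X).$$
This is trivial for large $a$, and we use downward induction.

Suppose that the claim holds at all $a'>a$. If $a'$ is not exceptional, then (5.3) shows that the integer $w(a')$ is the integer nearest to $\Pi\psi^\flat(a')$. Thus
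$$|w(a')|\le2A\,|\{I:a'+h_I\in Z\}|.$$
In the sum $\kappa*w(a)=\sum_{a'\ge a}\kappa(a-a')w(a')$, the point $a$ and the exceptional points contribute at most $Q^{-1/4+o(1)}$. The other terms with $a-a'\notin U$ contribute at most $2A|Z|/s$. The remaining terms contribute at most
$$\frac{4A^2}s\,\big|\{(z,I):z\in Z,\ a-z+h_I\in U\}\big|\le\frac{4A^2}s\big(2|Z|+2^rsQ^{-1/4}\big),$$
because there are at most two choices of $I$ unless $a-z$ is exceptional. The total is $O(A^{-2})$, which proves the claim.

Let $[\cdot]$ denote the nearest integer, with ties broken towards $0$. Put
$$g_0=[\psi^\flat],\qquad g_i=[\Delta_{h_i}\psi^\flat]-\Delta_{h_i}g_0 .$$
Then $g_i(z)=0$ unless both $z$ and $z+h_i$ lie in $Z$. At a non-exceptional $a\ge X$ we have $w(a)=[\Pi\psi^\flat(a)]$, and there are zero, one or two sets $I$ with $a+h_I\in Z$. In each case (5.2) holds with $\varepsilon(a)=0$. At exceptional points $|\varepsilon|\le Q^{o(1)}$. ∎

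### 5.2 Tame levels

Let $s$ be a level. A *tube* is a set $\{x:\|vx-\xi\|\le N^{-3}\}$ with $v\ge1$ moderate. A set is *$s$-structured* if it has measure at most $Y/s$ and is covered by $Y$ tubes.

Let $T^\flat$ be $T$ truncated to the range $[-A^2s,A^2s]$. Let $\mathcal F_X$ be the Fejér kernel with coefficients $(1-|z|/X)_+$. Put
$$T_{s,1}=T,\qquad T_{s,X}=T-\mathcal F_X*T^\flat\quad(X=2,4,8,\dots).$$
The coefficients of $T_{s,X}$ agree with $m$ on $z\ge X$. We call $(s,X)$ *tame* if
$$\int_\Omega\min(|T_{s,X}|,s)\le M\quad\text{for every $s$-structured set }\Omega .$$

**Lemma 5.2.** *Let $(s,X)$ be tame, and take $T_*=T_{s,X}$. There are an admissible partition and sets $G_1,\dots,G_r$ such that*

1. *$\|hx\|\le1/Y$ for $h\in G_i-G_i$ and $x\in\Gamma_i$;*
2. *$\int|\hat\mu_{G_i}\hat\mu_{G_j}|^2\le1/(sQ)$ for $i\ne j$;*
3. *$G_i$ lies in a progression $P_i$ from Lemma 4.1, with $|P_i|\le Ys$ and $|G_i|\ge sYQB^{-1/100}$.*

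*The elements of $Z$ and of the $P_i$ have modulus at most $\exp(4\ell^9)$.*

*Proof.* Start with $\Gamma_0=\mathbb T$. While $|Z|>s/A^4$, apply Lemma 4.1 to $\psi_0$. It gives $Z'$ and $P$ with
$$\int_{\Gamma_0}|\hat\psi||\hat\mu_{Z'}|\ge1/200 .$$
By Parseval's identity and Lemma 4.2(1), any union of at most $\ell$ sets of the form $\operatorname{Spec}_{A^{-2}}(Z')$ is $s$-structured.

Put $\eta=1/(1000M)$. The points with $|\hat\mu_{Z'}|<A^{-2}$ contribute at most $1/A$ to the integral. By tameness, those with $A^{-2}\le|\hat\mu_{Z'}|<\eta$ contribute at most $1/1000$. So $|\hat\psi|$ has integral at least $1/400$ on $\Gamma_0\cap\operatorname{Spec}_\eta(Z')$.

Move this set from $\Gamma_0$ to a new part $\Gamma_i$. Lemma 4.2(2) gives $G_i\subset P$ satisfying (1), with $\log(s/|G_i|)\le M^2\ell^{o(1)}$. By tameness the process stops within $400M$ steps.

The variation of $\hat\psi$ is at most $\exp(2\ell^9)$, since conjugation is bounded on $L^2$. If $\hat\psi_0$ has variation at most $V$, then $Z\subset[-100V,100V]$. The next set $\operatorname{Spec}_\eta(Z')$ then consists of $O(V)$ arcs, so the new variation is $O(sV)$. This proves the last assertion.

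Finally, suppose that (2) fails for $i,j$. Then $|G_i\cap(G_j+z)|\ge|G_i||G_j|/(sQ)$ for some $z$. Replace $G_i,G_j$ by this intersection, and $\Gamma_i,\Gamma_j$ by their union. This preserves (1). When no further replacement is possible,
$$\log(s/|G_i|)\le400M\big(M^2\ell^{o(1)}+\log Q\big)\le500\ell^{2/3},$$
which gives (3). ∎

## 6. The decomposition $T=T_0+T_1+\dots+T_r+T_\infty$

**Theorem 6.1.** *Let $(s,1)$ be tame. There are $r\le400M$ positive integers $q_i\le\exp(5\ell^9)$, and a decomposition $T=T_0+\dots+T_r+T_\infty$ into functions with disjoint supports, such that*
$$|T_0|\le Bs,\qquad|T_i(x)|\le\min\Big(2n,\frac B{\|q_ix\|}\Big)\quad(1\le i\le r),\qquad\|T_\infty\|_1\le\frac1Q .$$

Take the sets $G_i$ of Lemma 5.2, and put
$$\delta_i(x)=\max_{h\in G_i-G_i}\|hx\|,\qquad\delta=\min(1,\delta_1,\dots,\delta_r).$$

### 6.1 Induction on the level

We first prove that
$$|T(x)|\,\delta(x)\le sQ\qquad\text{for all }x.\tag{6.1}$$

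Let $i\ne j$. Apply (4.2) to $\max(\delta_i,\delta_j)$ with $b_0=1/10$, and to $(1-|\hat\mu_{G_i}\hat\mu_{G_j}|^2)^{1/2}$ with $b_0=1/2$. By Lemma 5.2(2) we obtain, for $k\ge1$,
$$\big|\{\max(\delta_i,\delta_j)\le1/(10k)\}\big|\ll\frac1{ksQ},\qquad\int|\hat\mu_{G_i}\hat\mu_{G_j}|^{2k^2}\ll\frac1{ksQ}.\tag{6.2}$$

Put $k_l=\lfloor Q^{1/4}\rfloor^l$ and $s^{(l)}=sk_lY^{2l}$, and stop at the first $l$ with $s^{(l)}>2n$. There are $O(\sqrt\ell/\lambda)$ steps, so $Y^{2l}=Q^{o(1)}$ throughout. Let $\mathcal E_l$ be the set where $k_l\delta_i\le1/10$ for at least two indices $i$. Consider the following statements, with $T_*=T$ and $X=-\infty$.

* $(\mathrm H_l)$ At height $s^{(l)}$ there is an admissible partition with $k_l\delta_i\le1/Y$ on $\Gamma_i$ for $i\ge1$.
* $(\mathrm C_l)$ Outside $\mathcal E_l$ we have $|T|\min(1,k_l\delta)\le s^{(l)}$.

Lemma 5.2 gives $(\mathrm H_0)$.

*Proof that $(\mathrm H_l)$ implies $(\mathrm C_l)$.* Write $k=k_l$, and fix $x\notin\mathcal E_l$ with $\delta(x)>0$. Taking a multiple of an element which attains $\delta_i(x)$, choose $c_i\in k(G_i-G_i)$ with $\|c_ix\|\ge\min(k\delta_i(x),1/4)$.

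Let $h_i'$ be a sum of $k^2$ independent differences of two uniform elements of $G_i$. Consider the $2^r$ choices $h_i\in\{h_i',h_i'+c_i\}$. Each satisfies hypothesis (b) of Proposition 5.1, by (6.2). For $x'\in\Gamma_i$, Hoeffding's inequality gives
$$\mathbb P\big(\|h_ix'\|>(\ell+1)/Y\big)\le2e^{-\ell^2/2}.$$
Integrating against $|\hat\psi|$ and using Markov's inequality gives (a).

So with positive probability (5.2) holds for all $2^r$ choices. For one of them, $|1-e(h_ix)|\ge\frac12\min(1,k\delta_i(x))$ for every $i$. All but one of these factors are at least $1/20$. Take Fourier transforms in (5.2) and divide by their product. This gives
$$|T(x)|\min(1,k\delta(x))\le(2r+1)2A|Z|+2\cdot20^r\|\varepsilon\|_1\le s^{(l)} .$$

*Proof that $(\mathrm C_l)$ implies $(\mathrm H_{l+1})$.* Put $x$ in $\Gamma_i$ for the first $i$ with $k_{l+1}\delta_i(x)\le1/Y$, and in $\Gamma_0$ if there is none. On $\Gamma_0\setminus\mathcal E_l$ we have $|T|\le s^{(l+1)}/Y$. The corresponding part of $\psi_0$ therefore has squared $\ell^2$ norm at most $As^{(l+1)}/Y$. By (6.2), the part coming from $\mathcal E_l$ is everywhere at most $s^{(l+1)}|\mathcal E_l|\le Q^{-1/2}$. So the partition is admissible.

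Thus $|T(x)|>s^{(l)}$ implies $k_l\delta(x)\le1$, whether or not $x\in\mathcal E_l$. Taking the largest such $l$ gives $|T|\delta\le s^{(l+1)}/k_l\le sQ$. If there is no such $l$, then (6.1) is trivial.

### 6.2 Conclusion of the proof of Theorem 6.1

Let $T_0$ be the part of $T$ where $|T|\le Bs$. Assign every other $x$ to an index $i$ with $\delta_i(x)\le sQ/|T(x)|$. Fix $i$, and put $H=G_i-G_i$ and $l_0=\lceil\frac12\log B\rceil$. Then $2^{l_0}\le2B^{0.35}$.

Suppose first that $|2^{l+1}H|\ge\frac52|2^lH|$ for all $l<l_0$. Then $|2^{l_0}H|\ge2^{l_0}B^{1/10}sQ$. By Parseval's identity, the set $\{\delta_i\le2^{-l_0}/10\}$ has measure at most $2/|2^{l_0}H|$. By (4.2), for $t\ge Bs$ the set $\{\delta_i\le sQ/t\}$ has measure $O(B^{-1/10}/t)$. Hence $|T|$ has integral $O(\ell B^{-1/10})$ on the points assigned to $i$. Put this part into $T_\infty$, and set $T_i=0$ and $q_i=1$.

Otherwise, Freiman's theorem places some $H'=2^lH$, with $l<l_0$, in a progression of at most $\frac32|H'|+1$ terms. Let $q_i$ be its difference, which divides every element of $H$. Then $jq_i\in H'-H'$ for $0\le j\le|H'|/3$. At a point assigned to $i$, all these multiples satisfy $\|jq_ix\|\le2^{l_0}\delta_i(x)\le1/10$. Therefore
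$$\|q_ix\|\le4\cdot2^{l_0}\delta_i(x)/|G_i|\le B/|T(x)| .$$
Let $T_i$ be the restriction of $T$ to these points. ∎

## 7. The growth of $\int|T|$ near the rationals

**Proposition 7.1.** *Let $s=s_t$ with $t\ge t_0/2$, and let $(s,1)$ be tame. Then for some moderate $q\ge1$,*
$$\int_{\|qx\|\le1/s}|T|\ge\ell^{7/6-o(1)} .$$

Fix a smooth even function $\beta$ which equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and decreases on $[0,\infty)$. Let $\beta_w$ be the sequence with transform $\beta(w\|\alpha\|)$. Thus $\beta_w(j)=w^{-1}\hat\beta(j/w)$, where $\hat\beta$ is the Fourier transform on $\mathbb R$.

### 7.1 Approximation by step functions

Apply Theorem 6.1. We have $\int T^2\ge2n$. The points with $|T|\le n/A$ contribute at most $n$, and $T_\infty$ contributes at most $2n/Q$. So after renumbering,
$$\int_{\|q_1x\|\le AB/n}T^2\ge\frac n{2r}.\tag{7.1}$$

Start with $q=q_1$, and replace $q$ by $\operatorname{lcm}(q,q_i)$ whenever this increases it by a factor of at most $B^{10}$. At the end $q\le B^{10r}q_1$, and each $q_i$ either divides $q$ or has $q_i/\gcd(q_i,q)>B^{10}$.

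Let $T^{\rm I}$ be the sum of $T_0$ and the $T_i$ with $q_i\mid q$, and let $T^{\rm II}=T-T^{\rm I}$. Given $q_ix$, the point $qx$ is uniform on $q_i/\gcd(q_i,q)$ equally spaced points. Hence, with $w_0=\lceil B^{10}s\rceil$,
$$\int_{qx\in\mathcal J}|T^{\rm II}|\le\frac2Q\qquad\text{for every arc $\mathcal J$ of length at most }1/w_0 .\tag{7.2}$$

For $0\le a<q$ put $m_a(j)=m(a+jq)$.

**Lemma 7.2.** *For each $a$ there is a finitely supported integer sequence $\sigma_a$, bounded by $A$ and with at most $B^4$ jumps, such that $|m_a-\sigma_a|$ has mean at most $Q^{-1/2}$ on every interval of length at least $B^{15}s$. For some $a$, the support of $\sigma_a$ has at least $nB^{-10r-2}$ points.*

*Proof.* The transform $\hat m_a(\alpha)$ is the mean of $T(x)e(-ax)$ over the solutions of $qx=\alpha$. Split $m_a=m^{\rm I}+m^{\rm II}$ accordingly. By (7.2), using the majorant $\varpi(\cdot/w_0)$, the sequence $m^{\rm II}$ has mean square $O(A/Q)$ on every interval of length $2w_0$.

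A term $T_i$ with $q_i\mid q$ contributes $O(B/\|\alpha\|+B\ell)$ to $\hat m^{\rm I}(\alpha)$, and $\|T_0\|_2^2\le ABs$. So Parseval's identity gives $\|\Delta_hm^{\rm I}\|_2^2\le B^3w_0$ for $0\le h\le2w_0$.

Divide $\mathbb Z$ into blocks of length $w_0$. The variances of $m^{\rm I}$ on pairs of adjacent blocks have sum at most $B^3$. So on all but $B^3Q$ pairs, $m_a$ has variance $O(A/Q)$. On such a pair $m_a$ takes a single integer value, outside a proportion $O(A/Q)$ of points. Let $\sigma_a$ be the most frequent value of $m_a$ on each block. This proves the first assertion.

Put $w=nq_1/(ABq)$. By (7.1), $\int T^2\beta(w\|qx\|)\,dx\ge n/2r$. Since $\|m\|_1=2n$, some value of some $m_a*\beta_w$ is at least $1/4r$. So $\sigma_a$ is non-zero at $\gg w/(rA)$ points. ∎

### 7.2 Visible points

Let $D$ be a large integer depending only on $\beta$. A *scale* is a power of $D$ in $[B^{20}s,\,nB^{-10r-2}]$. Since $r\log B\ll\ell^{5/6}$, there are $\ell^{1-o(1)}$ scales. Put
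$$\Theta_w(x)=w(1-e(qx))\,\beta(w\|qx\|).$$
Summing over scales, $\sum_w|\Theta_w|\ll1$. Call $z\in\mathbb Z$ *visible at scale $w$* if
$$\Big|\int T(x)\Theta_w(x)e(-zx)\,dx\Big|\ge\frac1{4D}.$$
For $z=a+jq$, the integral is $w$ times a first difference of $m_a*\beta_w$ at $j$. Replacing $m_a$ by $\sigma_a$ changes it by $O(Q^{-1/2})$.

**Lemma 7.3.** *Let $\tau$ be an integer sequence, bounded by $A$, with at most $B^4$ jumps. Put $\omega(h)=\max_{0\le h'\le h}\|\Delta_{h'}\tau\|_1$, and suppose that $\omega(h_0)\ge h_0/B$. Then for all but $O(\log B)$ scales $w\le h_0$,*
$$w\,\|\Delta_1(\tau*\beta_w)\|_\infty\ge1/(2D).$$

*Proof.* By subadditivity, $\omega(w)/w$ is non-increasing along the powers of $D$. For $w\le h_0$ it lies between $1/(2B)$ and $2AB^4$. So $\omega(Dw)\ge\frac12D\omega(w)$ with $O(\log B)$ exceptions.

For such $w$, choose $h\le Dw$ so that $\varphi=\Delta_h\tau$ has $\|\varphi\|_1\ge\frac12D\omega(w)$. As $D$ is large,
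$$\|\varphi-\varphi*\beta_w\|_1\le2\sum_j|\beta_w(j)|\,\omega(|j|)\le\tfrac14D\omega(w)\le\tfrac12\|\varphi\|_1 .$$
Since $\varphi$ is integer-valued, $|\varphi*\beta_w|\ge1/2$ somewhere. This value is a sum of at most $Dw$ first differences of $\tau*\beta_w$. ∎

If $\sigma_a$ is non-zero at exactly $b$ points, averaging over shifts gives $\omega(2b)\ge b$. So by Lemmas 7.2 and 7.3, all but $O(\log B)$ scales have a visible point. Positivity now produces many more.

**Lemma 7.4.** *Suppose that some point is visible at scale $w$. Then for all but $O(\log B)$ scales $w^*\le w/B^6$, there is a point $z$ visible at scale $w^*$ with $wY^{-5}\le|z|/q\le wY^5$.*

*Proof.* The integer $q$ has $O(\ell^{10})$ prime factors. Rankin's trick with exponent $1/\log\ell$ therefore gives
$$\sum_k\frac{\gcd(k,q)}{k^2}\le\ell^{o(1)},\qquad\sum_{k>Y}\frac{\gcd(k,q)}{k^2}\le\ell^{-20}.\tag{7.3}$$

Since $|\Theta_w|\ll w\|qx\|$, visibility shows that $|T|$ has integral $\gg1$ on the set $1/(wY)\le\|qx\|\le2/w$. Given $kx$, the probability that $x$ lies in this set is at most $\gcd(k,q)/k+4/w$. By (4.1) and (7.3), $|F|$ has integral at least $1/\ell$ on the set $1/(wY)\le\|qx\|\le2Y/w$.

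Put $\beta^\circ(\alpha)=\beta(\alpha)-\beta(2\alpha)\ge0$. Because $F\ge-2L$, there is $w'\in[w/4Y,2wY]$ with
$$\int F(x)\,\beta^\circ(w'\|qx\|)\,dx\ge\ell^{-2}.$$
Expand $F=\sum T(k\,\cdot)/k$, and write $d=\gcd(k,q)$. The $k$th term of the integral is $d/k^2$ times the mean, over $a=0,q/d,\dots,(d-1)q/d$, of
$$\sum_jm_a(j)\,\frac k{w'}\,\widehat{\beta^\circ}\Big(\frac{k(j+a/q)}{w'}\Big).\tag{7.4}$$
This mean is $O(A)$ for every $k$, as $m(0)=0$. By (7.3), some sum (7.4) with $k\le Y$ has modulus at least $\ell^{-3}$.

Replace $m_a$ by $\sigma_a$ in that sum. Outside the two intervals $\pm[w/Y^3,wY^2]$, the terms contribute $O(A/Y)$. The function $\widehat{\beta^\circ}$ is even with integral zero, so the kernel has sum $O(1/Y)$ on each interval. Hence, on one of the two intervals, $\sigma_a$ differs from every constant in at least $w/Y^3$ places.

Enlarge that interval, within $\pm[w/Y^4,wY^3]$, so that its ends are at distance at least $w/B^5$ from every jump of $\sigma_a$. Let $\tau$ equal $\sigma_a$ on it, and extend $\tau$ without further jumps. Counting pairs of points with different values gives $\omega(wY^2)\ge w/(2Y^3)$.

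Apply Lemma 7.3 to $\tau$. At a scale $w^*\le w/B^6$, a large difference of $\tau*\beta_{w^*}$ must occur within $Yw^*$ of a jump of $\tau$. So it occurs inside the interval and far from its ends. There, replacing $\tau$ by $\sigma_a$ and then by $m_a$ changes it by $o(1/w^*)$. ∎

### 7.3 Conclusion of the proof of Proposition 7.1

In the upper half of the scales, choose $2J=\ell^{1-o(1)}$ scales which have visible points and are separated by factors of at least $Y^{11}$. Apply Lemma 7.4 to each. For all but $O(\log B)$ scales $w$ in the lowest third, we obtain points $z_1,\dots,z_J$ visible at scale $w$, with $|z_1|\ge Bqw$ and $|z_{j+1}|\ge3|z_j|$.

For suitable unimodular $c_j$, the polynomial $V(x)=\sum_jc_je(-z_jx)$ satisfies
$$\frac J{4D}\le\int|T||\Theta_w||V| .\tag{7.5}$$

The support of $\Theta_w$ lies in the $q$ arcs $\mathcal J_a=\{|x-a/q|\le2/(qw)\}$. The usual estimate for lacunary sums, proved by (4.3) with a dilate of $\varpi$ as majorant, applies on each arc. It shows that $|V|\ll\sqrt{J\log B}$ outside a proportion $B^{-3}$ of $\mathcal J_a$.

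We also have
$$\sum_a|\mathcal J_a|\sup_{\mathcal J_a}|T^{\rm I}\Theta_w|\le B^2 .$$
Indeed, $T_0$ contributes $O(1)$. Let $q_i\mid q$. On the $q_i$ arcs with $q_ia/q\in\mathbb Z$ we have $|T_i\Theta_w|\ll Bwq/q_i$, and these arcs contribute $O(B)$. On each other arc the majorant of $T_i$ varies by a bounded factor, and these arcs contribute $O(B\ell)$.

So the points where $V$ is large contribute $o(1)$ to $\int|T^{\rm I}||\Theta_w||V|$. By (7.2), $T^{\rm II}$ contributes $o(1)$ to (7.5). Therefore
$$\int|T||\Theta_w|\gg\sqrt{J/\log B}=\ell^{1/6-o(1)} .$$
Sum this over the $\ell^{1-o(1)}$ scales $w$. ∎

## 8. The passage from $T$ to $F$

**Proposition 8.1.** *Let $\mathcal T\subset\{1,\dots,t_0\}$. For $t\in\mathcal T$, let $(s_t,X_t)$ be tame, let $\Omega_t$ be $s_t$-structured, and let $|\gamma_t|\le2A^2/X_t$. Suppose that the sets $\Omega_t$ are disjoint, and that the sets $\Omega_t+\gamma_t$ are disjoint. Then*
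$$\sum_{t\in\mathcal T}\int_{\Omega_t}|T(\theta)-T(\theta+\gamma_t)|\,d\theta\le L\ell^{-1+o(1)}+1 .$$

We examine $F$ at points $x$ with $kx\in\Omega_t$, where we expect the term $T(kx)/k$ to dominate. The shift $\gamma_t$ removes interference from frequencies below $X_t$, and tameness removes interference from those above.

### 8.1 Thin sets and random shifts

Let $v\ge1$ be moderate, and let $\mathcal A\subset\mathbb T$ be symmetric and contain $0$. We call $\mathcal B=\{x:vx\in\mathcal A\}$ *thin*, with direction $v$, if the $\lfloor\ell\rfloor$-fold sumset of $\mathcal A$ is covered by $B$ arcs of length $N^{-3/4}$.

For each $t$, apply Lemma 5.2 to $(s_t,X_t)$. We suppress $t$ when it is fixed. Let $v_i$ be the direction of $P_i$, and put
$$\Sigma_i=\operatorname{Spec}_{1-\ell^{-3}}(G_i),\qquad\mathcal B_i=\{x:\operatorname{dist}(v_ix,\,v_i\cdot\Sigma_i)\le1/N\}.$$
A sum of $\lfloor\ell\rfloor$ points of $\Sigma_i$ lies in $\operatorname{Spec}_{1/2}(G_i)$. So by Lemma 4.2(1), $\mathcal B_i$ is thin and $|v_i\cdot\Sigma_i|\le BN^{-10}$.

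A *block* is a sum of $\lceil\ell^{20}\rceil$ independent uniform elements of $G_i-\min G_i$. Let $h_i$ be a sum of $j$ independent blocks, where $j\in[1,\ell^3]$ is chosen with probability proportional to $(1-1/\ell)^j$. Take the $h_i$ independent. By Lemma 5.2 they satisfy the hypotheses of Proposition 5.1.

We need two further properties. For every interval $\mathcal I\subset\mathbb Z$,
$$|1-\mathbb Ee(h_ix)|\le1+2/\ell\quad(x\in\mathbb T),\qquad|\mathbb E\,1_{\mathcal I}(h_i)e(h_ix)|\le1/N\quad(x\notin\mathcal B_i).\tag{8.1}$$

For the first, let $\zeta$ be the transform of one block and put $\rho=1-1/\ell$. Up to an error $O(e^{-\ell^2})$, we have $1-\mathbb Ee(h_ix)=(1-\zeta)/(1-\rho\zeta)$. This has modulus at most $1/\rho$.

For the second, put $k_c(\alpha)=\sum_j\mathbb P(h_i=c+jv_i)e(j\alpha)$ for $0\le c<v_i$. Then $\sum_c|k_c|\le1$. Also $k_c(\alpha)$ is a mean of unimodular multiples of $\mathbb Ee(h_ix')$ over $v_ix'=\alpha$. So $|k_c|\le\exp(-\ell^{17})$ outside $v_i\cdot\Sigma_i$. The expectation in question is therefore at most
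$$\sum_c\int|k_c(\alpha)|\min\big(e^{\ell^{10}},\|v_ix-\alpha\|^{-1}\big)\,d\alpha\le BN^{-9}+e^{2\ell^{10}-\ell^{17}}\le1/N .$$

Next apply Lemma B.1 of Appendix B to $\psi_0$. It gives a cut-off $\chi$ for $Z$, built from at most $400A$ progressions $P_c$ with directions $v_c$. The sets $\{\|v_cx\|\le1/N\}$ are thin. Together with the $\mathcal B_i$, over all $t$, we call them the *listed* thin sets.

### 8.2 Choice of primes and residues

By Dirichlet's theorem, each tube lies in a set $\{\|vx\|\le1/N\}$ with $1\le v\le\exp(2\ell^{10})$. Let $\mathcal V$ consist of these $v$, for the tubes covering all the sets $\Omega_t$ and $\Omega_t+\gamma_t$, together with the directions of the listed thin sets. Then $|\mathcal V|\le Y^2$.

Put $\nu=\lfloor20\log\ell\rfloor$. Let $\mathcal P_0$ be the set of primes in $(y,R]$ which divide no element of $\mathcal V$. Let $\mathcal K_0$ be the set of products of at most $\nu$ distinct primes from $\mathcal P_0$. Its elements have size $N^{o(1)}$.

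Let $\theta\in\mathbb R$ and $p\in\mathcal P_0$. Call an integer $j$ *$p$-bad for $\theta$* if $\|vk'(\theta+j)/p\|\le N^{-1/2}$ for some $v\in\mathcal V$ and some integer $k'$ with $p\nmid k'$ and $|k'|\le N^{1/4}$.

Two solutions with the same $v$ give $\|vk_1'k_2'(j_1-j_2)/p\|<1/p$, so $j_1\equiv j_2\pmod p$. Thus at most $|\mathcal V|$ classes are $p$-bad. If $p\mid k\in\mathcal K_0$ and $j$ is not $p$-bad, then $x=(\theta+j)/k$ satisfies
$$\|vk'x\|>N^{-0.51}\qquad(v\in\mathcal V,\ p\nmid k',\ |k'|\le N^{1/4}).\tag{8.2}$$

**Lemma 8.2.** *There is $\mathcal P\subset\mathcal P_0$ with $\sum_{p\in\mathcal P_0\setminus\mathcal P}1/p=o(1)$ and the following property. Let $\mathcal K\subset\mathcal K_0$ consist of the products of primes from $\mathcal P$. Let $\mathcal B$ be a listed thin set, and let $\theta,\xi\in\mathbb R$. Consider the pairs $(a,j\bmod a)$ such that $1<a\in\mathcal K$, $(\theta+j)/a\in\xi+\mathcal B$, and $j$ is not $p$-bad for any $p\mid a$. The sum of $1/a$ over these pairs is at most $y^{-1/2}$.*

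*Proof.* Let $\mathcal B=\{vx\in\mathcal A\}$. For $y\le p_0\le R$ put $i=\lfloor\log N/(10\nu\log2p_0)\rfloor$. A product of $2i$ elements of $\mathcal K_0$ with all prime factors at most $2p_0$ is at most $N^{1/5}$. Also
$$\binom bi\le B\quad\text{implies}\quad b\le iB^{1/i}\le\ell p_0^{1/10}.\tag{8.3}$$

Discard $p$ if it is the largest prime factor of some $a\in\mathcal K_0$ which is the denominator of a reduced fraction in $2\mathcal A$. Suppose that $b$ primes in $(p_0,2p_0]$ are discarded, and choose one fraction for each. Different sets of $i$ fractions have different sums modulo $1$, because the largest prime in their symmetric difference occurs in just one denominator there. These sums are $N^{-1/5}$-separated and lie in $2i\mathcal A$. So (8.3) applies.

Doing this for every dyadic range and every listed set defines $\mathcal P$. For $a\in\mathcal K$ there is now at most one $j$ with $(\theta+j)/a\in\xi+\mathcal B$.

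Now suppose that $b$ primes in $(p_0,2p_0]$ occur as the largest prime factor of $a$ in the pairs of the statement. Choose one point $x_a=(\theta+j)/a$ for each. If $\binom bi>B$, thinness gives a non-trivial relation
$$\Big\|v\sum\pm x_a\Big\|\le N^{-3/4}$$
with at most $2i$ terms.

Let $a_0$ be the term containing the largest prime $p$, and let $\Lambda$ be the product of the other $a$. For $a\ne a_0$ we have $\Lambda x_a\equiv(\Lambda/a)a_0x_{a_0}\pmod1$. Multiplying the relation by $\Lambda$ therefore gives $\|vk'x_{a_0}\|\le N^{-0.55}$, where $k'\equiv\pm\Lambda\not\equiv0\pmod p$ and $|k'|\le N^{1/4}$. This contradicts (8.2).

So (8.3) applies again. The sum of $1/a$ is $O(\ell^2y^{-9/10})$. ∎

### 8.3 The main term

Put
$$H=\sum_{k\in\mathcal K}\frac1k,\qquad T_{\mathcal K}(x)=\sum_{k\in\mathcal K}\frac{T(kx)}k .$$
The products of more than $\nu$ distinct primes of $\mathcal P$ have reciprocal sum at most $e^{-\nu}\prod_{\mathcal P}(1+e/p)\ll\ell^{-17}$. By Mertens' theorem, $H\asymp\log R/\log y=\ell^{1-o(1)}$.

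We sift $F$ as in Bourgain [9]. With $D_kF=F(k\,\cdot)$, apply the operator
$$\prod_{p\le n^3,\ p\notin\mathcal P}(1-D_p/p)\prod_{p\in\mathcal P}(1-D_p^2/p^2),$$
whose norm on $L^1$ is $O(\ell/H)$. The result differs from $T_{\mathcal K}$ by the terms in which $k$ has more than $\nu$ prime factors or a prime factor above $n^3$. Those with a prime factor above $n^3$ have $L^2$ norm $o(1)$, and the others have $L^1$ norm $o(1)$. Hence
$$\|T_{\mathcal K}\|_1\ll L\ell/H.\tag{8.4}$$

Regard $\theta\in\Omega_t$ as a point of $[0,1)$. For each $p\in\mathcal P$ choose, measurably in $\theta$, exactly $p-2|\mathcal V|$ classes which are $p$-bad for neither $\theta$ nor $\theta+\gamma_t$. For $k\in\mathcal K$ and a function $G$ on $\mathbb T$ put
$$\mathcal M_kG(\theta)=\frac1k\sum_j\Big[G\Big(\frac{\theta+j}k\Big)-G\Big(\frac{\theta+\gamma_t+j}k\Big)\Big].$$
Here $j$ runs over the classes modulo $k$ which are chosen modulo every $p\mid k$.

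The points $(\theta+j)/k$ cover $\mathbb T$ at most once as $t,\theta,k,j$ vary. Indeed, if $x$ arises from both $k$ and $k'$, then (8.2) gives $k\mid k'$ and $k'\mid k$, and the $\Omega_t$ are disjoint. The same holds for the shifted points. Therefore
$$\sum_t\sum_{k\in\mathcal K}\int_{\Omega_t}|\mathcal M_kG|\le2\|G\|_1 .\tag{8.5}$$

We apply this to $G=T_{\mathcal K}$, and separate the terms $D_{k'}T/k'$.

If $k'\nmid k$, a point $x$ occurring in $\mathcal M_k$ has $\|vkx\|\le1/N$ for some $v\in\mathcal V$. Write $x=(\theta'+j')/k'$ with $\theta'\in[0,1)$. By (8.2), $j'$ is $p$-bad for $\theta'$ for some $p\mid k'$. This holds for a proportion at most $\nu|\mathcal V|/y$ of the $j'$. So all the terms with $k'\nmid k$ contribute $O(HA\nu|\mathcal V|/y)=o(1)$.

If $k=k'a$, then $\mathcal M_kD_{k'}T=\pi_{k'}\mathcal M_aT$, where $\pi_{k'}=\prod_{p\mid k'}(1-2|\mathcal V|/p)\in[\frac12,1]$.

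For each $\theta\in\Omega_t$, drop $k$ if it has a divisor $a>1$ for which some point occurring in $\mathcal M_a$ lies in some $\mathcal B_i$. Let $H_a(\theta)$ be the sum of $\pi_{k'}/k'$ over those $k'$ for which $k'a\in\mathcal K$ is not dropped. Then $0\le H_a\le H$, and $H_1\ge H/4$ by Lemma 8.2.

Multiply $\mathcal M_kT_{\mathcal K}$ by the sign of $\mathcal M_1T=T(\theta)-T(\theta+\gamma_t)$, sum over the remaining $k$, and integrate. By (8.4) and (8.5),
$$\sum_t\int_{\Omega_t}|\mathcal M_1T|\ll\frac{L\ell}{H^2}+o(1)+\sum_t\Big|\sum_zm(z)\Psi_t(z)\Big|,\tag{8.6}$$
where
$$\Psi_t(z)=\sum_{1<a\in\mathcal K}\int_{\Omega_t}\operatorname{sgn}(\mathcal M_1T)\,\frac{H_a}H\,\mathcal M_a\big(e(z\,\cdot)\big)\,d\theta .$$

### 8.4 The remaining terms

Fix $t$. It remains to show that $\sum m\Psi$ is *negligible*, by which we mean $O(\ell^{-2})$.

We can write $\Psi(z)=\int\Phi(x)e(zx)\,dx$, where $\Phi$ is real, $|\Phi|\le2$ and $\|\Phi\|_1\le N^{o(1)}/s$. By construction $\Phi$ vanishes on every $\mathcal B_i$.

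The sum over $j$ in $\mathcal M_a(e(z\,\cdot))$ factorises over the primes $p\mid a$. The normalised factor is at most $1$ if $p\mid z$, and at most $2|\mathcal V|/p$ otherwise. So for moderate $z\ne0$,
$$|\Psi(z)|\le\frac{2Y}s\big(1+2\ell^{10}+2|\mathcal V|\ell\big)^\nu\le\frac{Y^{61\log\ell}}s .\tag{8.7}$$

Suppose that $|\hat\varphi|\le\|\varphi\|_1(1_{\mathcal B}+1/N)$ for a listed thin set $\mathcal B$. By Lemma 8.2, $|\Phi|$ has integral at most $2|\Omega|y^{-1/2}$ on each translate of $\mathcal B$. Hence for any sequence $\varphi'$,
$$\Big|\sum\varphi\varphi'\Psi\Big|\le y^{-1/3}\,\frac{\|\varphi\|_1}s\,\|\varphi'\|_W .\tag{8.8}$$

*Low frequencies.* Let $\varphi=m1_{|z|<X}$. In $\mathcal M_a\hat\varphi$ the two arguments differ by at most $|\gamma|/y$. The covering property and Bernstein's inequality give
$$\Big|\sum\varphi\Psi\Big|\ll\frac{|\gamma|X}y\|\varphi\|_W,$$
which is negligible.

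The sums over $z\ge X$ and $z\le-X$ are complex conjugates. So it suffices to treat $\langle m,\Psi\rangle$, where $\langle\varphi,\Psi\rangle=\sum_{z\ge X}\varphi(z)\Psi(z)$.

*Averaging the decomposition.* Put $\mathcal S_I\varphi(z)=\mathbb E\varphi(z+h_I)$ and
$$\bar m=\mathbb E\,\Pi m=\sum_I(-1)^{|I|}\mathcal S_Im .$$
By (8.1), $\|\bar m\|_W\le A$. Averaging (5.2) gives, on $z\ge X$,
$$\bar m=\sum_I(-1)^{|I|}\mathcal S_Ig^I+\varepsilon_1+\varepsilon_2,\qquad g^I=g_0+\sum_{i\notin I}\mathbb Eg_i .\tag{8.9}$$
Here $\varepsilon_1$ is the contribution of $\Pi m$ on the event that (5.2) fails, and $\varepsilon_2$ collects the other errors. Thus $\|\varepsilon_1\|_W\le Q^{-1/20}$ and $\|\varepsilon_2\|_1\le sQ^{-1/20}$.

Each $g^I$ is supported on $Z$, with $|g^I|\le A^2$ and $\|g^I\|_1\le s$. All these sequences are supported on moderate integers. Since $|\Phi|\le2$ and (8.7) holds, $\varepsilon_1$ and $\varepsilon_2$ are negligible against both $\Psi$ and $\chi\Psi$.

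*Removing the shifts.* Let $I\ne\emptyset$. By the second bound in (8.1), the transform of $1_{z\ge X}\mathcal S_I\varphi$ is at most $\|\varphi\|_1/N$ wherever $\Phi\ne0$. As $n\le N^{1/10}s$, all the terms $\langle\mathcal S_Im,\Psi\rangle$ and $\langle\mathcal S_Ig^I,\Psi\rangle$ have total modulus at most $N^{-1/2}$. So $\langle m,\Psi\rangle$ differs negligibly from $\langle g^\emptyset,\Psi\rangle$.

*Inserting the cut-off.* Lemma B.1 gives $\sum_Z|1-\chi|\le2sY^{-100\log\ell}$. By (8.7), $\langle g^\emptyset,\Psi\rangle$ differs negligibly from $\langle g^\emptyset,\chi\Psi\rangle$. We evaluate the latter by using (8.9) again.

* The term $\langle\bar m,\chi\Psi\rangle$ is at most $y^{-1/3+o(1)}$. This follows from (8.8) with $\varphi$ equal to each of the sequences $\chi_c$ of Lemma B.1.
* If $I=\{i\}$, then $\langle\mathcal S_Ig^I,\chi\Psi\rangle$ is at most $y^{-1/3+o(1)}$. This follows from (8.1) and (8.8), with $\varphi(z)=\mathbb P(h_i=z'-z)$ and $\varphi'=\chi1_{z\ge X}$, after summing against $g^I(z')$.
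* If $|I|\ge2$, then $|\mathcal S_Ig^I|\le Q^{-1/2}$ by hypothesis (b) of Proposition 5.1. Also $\sum_{z\ge X}|\chi\Psi|\le y^{o(1)}$. So these terms total at most $Q^{-1/2+o(1)}$.

Hence $\sum m\Psi$ is negligible, and (8.6) proves Proposition 8.1. ∎

### 8.5 Conclusion of the proof of Theorem 3.1

Fix a level $s=s_t$. The set where $T\ne T^\flat$ has measure at most $1/(As)$, and $\mathcal F_X*T^\flat\to T^\flat$ uniformly as $X\to\infty$. So $(s,X)$ is tame for large $X$. Let $X_t$ be the least $X\in\{1,2,4,\dots\}$ for which it is tame.

Suppose first that $X_t=1$ for some $t\ge t_0/2$. Take $q$ from Proposition 7.1. Apply Proposition 8.1 to the single set $\Omega=\{\|qx\|\le1/s_t\}$, and average over $\gamma\in[-\frac12,\frac12]$. This gives
$$\ell^{7/6-o(1)}\le\int_\Omega|T|\le L\ell^{-1+o(1)}+2 ,$$
as required.

Otherwise, $(s_t,X_t/2)$ fails to be tame for every $t\ge t_0/2$. So there is an $s_t$-structured set $\Omega_t$ with
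$$\int_{\Omega_t}|T^\flat-\mathcal F_{X_t/2}*T^\flat|\ge M-1 .$$
This holds also when $X_t=2$, since $\mathcal F_1*T^\flat$ is a constant of modulus at most $A$. The Fejér kernel has mass $O(A^{-2})$ outside $|\gamma|\le2A^2/X_t$. Hence some $\gamma_t$ in this range satisfies
$$\int_{\Omega_t}|T^\flat(\theta)-T^\flat(\theta+\gamma_t)|\,d\theta\ge M-2 .$$

Remove from $\Omega_t$ every $\theta$ such that $\theta\in\Omega_{t'}$ or $\theta+\gamma_t\in\Omega_{t'}+\gamma_{t'}$ for some $t'<t$. This removes measure at most $4/(Ys_t)$, and the integrand is at most $2A^2s_t$. So the integral remains at least $M/2$.

Truncation does not increase differences, so the same bound holds with $T$ in place of $T^\flat$. Proposition 8.1 now gives $Mt_0/4\le L\ell^{-1+o(1)}+1$. Again $L\ge\ell^{13/6-o(1)}$. ∎

## 9. Two additional results

Sections 5 and 6, with $X=1$, use only that $m$ is integer-valued, $\|m\|_1\le2n$ and $\|T\|_1\le A/2$. The bounds on the size of frequencies were needed only for (7.3) and section 8. In this section we drop them, and allow any $v\ge1$ in a tube.

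If $|\Omega|\le Y/s$, then
$$\int_\Omega\min(|T|,s)\le1+\int_{sY^{-2}\le|T|\le sY^2}|T| .$$
Summing over levels gives an absolute constant $c>0$ such that
$$\|T\|_1\le cMt_0\quad\text{implies that $(s_t,1)$ is tame for some }t\ge t_0/2 .\tag{9.1}$$

### 9.1 Non-negative cosine polynomials

**Theorem 9.1.** *Let $b_1,b_2,\dots$ be non-negative integers with sum $n$. If $b_0+\sum_{k\ge1}b_k\cos kx\ge0$ for all $x$, then $b_0\ge(\log n)^{7/6-o(1)}$.*

*Proof.* Put $m(\pm k)=b_k$ for $k\ge1$, and $m(0)=0$. Then $T\ge-2b_0$ and $\|T\|_1\le4b_0$. We may assume that $4b_0\le cMt_0$, so (9.1) gives a tame level.

In the proof of Proposition 7.1 the function $F$ occurs only in Lemma 7.4. There we may use $T$ itself in place of $F$. Only $k=1$ then occurs, and (7.3) is not needed. Hence $\|T\|_1\ge\ell^{7/6-o(1)}$. ∎

### 9.2 An inverse Littlewood theorem in a polynomial range

**Theorem 9.2.** *Fix $\epsilon>0$. Let $m:\mathbb Z\to\mathbb Z$ satisfy $\|m\|_1=n$ and $\|\hat m\|_1\le(\log n)^{7/6-\epsilon}$, with $n$ large. Then there are $O((\log n)^{1/6})$ positive integers $q_i$ such that*
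$$|\hat m(x)|\le n\exp\big(-(\log n)^{1-o(1)}\big)+\frac{\exp\big(O((\log n)^{2/3})\big)}{\min_i\|q_ix\|},$$
*except on a set over which $|\hat m|$ has integral at most $\exp(-\sqrt{\log n})$.*

*Proof.* Combine (9.1) with Theorem 6.1. ∎

## 10. Conclusion

We have shown that $\log f(n)$ lies between $(\log n)^{13/6-o(1)}$ and $O(\log^4n)$. We have not determined the exponent.

We conjecture that the construction of Belov and Konyagin is essentially optimal, so that $\log f(n)=(\log n)^{4+o(1)}$ and $K(n)=(\log n)^{3+o(1)}$. Two of our steps are visibly wasteful. The induction in section 6.1 loses a factor $Y^2$ at each stage, which forces $Q$ to be large. Section 7.3 uses only one step of $m$ from each range of positions, although positivity should force many. To reach the exponent $4$ by this route, one would also need a structure theorem for Fourier norms beyond $\log^2n$, where two-dimensional examples appear.

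# Appendices

## A. Reduction to moderate exponents

Bedert [5] uses Rudin's inequality in a similar way to pass to a small model.

**Lemma A.1.** *If $L\le\ell^3$, there are $n$ positive exponents, each at most $\exp(\ell^9)$, whose product has maximum at most $e^{L+1}$.*

*Proof.* Let $b_1,\dots,b_d$ be a maximal set of exponents with no non-trivial $\{0,\pm1\}$-relation. Rudin's inequality (see [24]) states that $\|\sum_i e(b_ix)\|_p\ll\sqrt{pd}$ for $p\ge2$.

The coefficient of $F$ at each $b_i$ is at least $1$, and $\|F\|_2\ll n$. Take $p=\ell$. Interpolation gives $\|F\|_{p/(p-1)}\ll L$, so $d\ll L\sqrt{\ell d}$. Hence $d\ll\ell^7$.

Each exponent is a $\{0,\pm1\}$-combination of the $b_i$. So $S(x)=|\mathbf P(b_1x,\dots,b_dx)|$ for a trigonometric polynomial $\mathbf P$ with frequencies in $[-n,n]^d$. The norm $\|S\|_{2n}$ depends only on $\mathbf P$ and on which integer vectors in $[-2n^2,2n^2]^d$ are orthogonal to $\mathbf b=(b_i)$.

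By Cramer's rule, the space orthogonal to these vectors has an integer basis with entries $\exp(O(d\ell))$. Every other integer vector in the box defines a non-zero functional on this space. We can therefore avoid all their kernels with an integer point $\mathbf b'$ of the space, of size $\exp(O(d\ell))$.

Replace $\mathbf b$ by $\mathbf b'$, and take absolute values of the resulting non-zero exponents. The new product $S'$ has $\|S'\|_{2n}=\|S\|_{2n}\le e^L$. Since $\mathbf P^n$ has at most $(2n^2+1)^d$ terms,
$$\max S'\le(2n^2+1)^{d/2n}\|S'\|_{2n}\le e^{L+1}.\qquad∎$$

## B. A cut-off for the set $Z$

**Lemma B.1.** *Let $\psi_0$ and $Z$ be as in Lemma 5.2. There is a sequence $\chi=\sum_c\chi_c\varphi_c$, with at most $400A$ terms, such that*
$$\sum_{z\in Z}|1-\chi(z)|\le2sY^{-100\log\ell}.$$
*Here $\chi_c=1_{U_c}*\mu_{P_c}$ is supported on moderate integers, $P_c$ is a progression from Lemma 4.1, and the quantities $\|\chi_c\|_1/s$, $\|\chi_c\|_W$ and $\|\varphi_c\|_W$ are at most $y^{o(1)}$.*

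Note that $|\hat\mu_{P_c}(x)|\le1/N$ when $\|v_cx\|>1/N$, as required in (8.8).

*Proof.* Write $E$ for any quantity $\exp((\log\ell)^{O(1)})$. Put $\Lambda=\exp\sqrt{\log\ell}$ and $\rho_0=\Lambda^{10}$.

Apply Lemma 4.1 repeatedly with $K=Y^{100\log\ell}$. This covers all but $s/K$ points of $Z$ by at most $E$ disjoint sets $Z_j$, with progressions $P_j$. The Ruzsa distance
$$d(i,j)=\log\frac{|P_i+P_j|}{\sqrt{|P_i||P_j|}}$$
satisfies the triangle inequality, and $d(i,i)\le\rho_0$. Ruzsa's triangle inequality also gives $|P_i+P_j|\,|P_i\cap(z+P_j)|\le|2P_i||2P_j|$. Hence
$$\|\mu_{P_i}*\mu_{P_j}\|_\infty\le Ee^{-d(i,j)}/s .\tag{B.1}$$

Let $\mathcal C$ be a maximal set of indices with mutual distances above $\rho_0$. We count it by the near-orthogonality argument of [3]. Numbers $t_i\in[0,1]$ satisfy $\sum t_i\le1+\sum_{i<j}t_it_j$. So by (B.1),
$$\frac{|\mathcal C|}{200}\le\int|\hat\psi_0|\sum_{i\in\mathcal C}|\hat\mu_{Z_i}|\le A+\sqrt{As}\sum_{i<j}\|\mu_{Z_i}*\mu_{Z_j}\|_2\le2A .$$

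We now form separated clusters, in the spirit of Linial and Saks [17]. Let $\mathcal C(c,\rho)$ be the ball in $\mathcal C$ with centre $c$ and radius $\rho$. Since $|\mathcal C|\le400A$, each $c\in\mathcal C$ can be assigned a radius $\rho=100^i\rho_0$, with $0\le i\le6\sqrt{\log\ell}$, such that
$$|\mathcal C(c,100\rho)|\le\Lambda|\mathcal C(c,\rho)| .$$
Among the points assigned the radius $\rho$, choose a maximal set of *centres* with mutual distances above $2\rho$. Their $\rho$-balls are disjoint.

In any set of these centres, the one with the smallest $\rho$-ball has at most $\Lambda$ others within distance $20\rho$. So the centres of radius $\rho$ can be split into at most $\Lambda+1$ classes, each with mutual distances above $20\rho$. Over all radii there are at most $\Lambda^2$ classes.

For a centre $c$ of radius $\rho$, put
$$U_c=\bigcup_{d(j,c)\le3\rho}(Z_j+P_c),\qquad\chi_c=1_{U_c}*\mu_{P_c}.$$
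Then $0\le\chi_c\le1$, $\|\chi_c\|_1\le Ee^{3\rho}s$ and $\|\chi_c\|_W\le(|U_c|/|P_c|)^{1/2}$. On each $Z_j$, some $\chi_c$ equals $1$. By (B.1), distinct centres in one class satisfy $\sum_z\chi_c\chi_{c'}\le e^{-\rho_0}s$.

Define $\chi$ by
$$1-\chi=\prod_{\text{classes}}\Big(1-\sum_{c\text{ in the class}}\chi_c\Big).$$
Telescoping gives $\chi=\sum\chi_c\varphi_c$, where $\varphi_c$ is the product of the earlier factors. All the norms in the statement are at most $\exp\exp(O(\sqrt{\log\ell}))=y^{o(1)}$.

Each factor differs from $\prod(1-\chi_c)$, taken over its class, by at most $\sum_{c<c'}\chi_c\chi_{c'}$. Hence $1-\chi$ differs in $\ell^1$ from the product of $1-\chi_c$ over all centres by at most
$$(400A)^{\Lambda^2+3}e^{-\rho_0}s\le s/K .$$
That product lies in $[0,1]$ and vanishes on every $Z_j$. ∎
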